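\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,booktabs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}

\title[Pointed elliptic curves in positive characteristic]{Unirationality of the moduli spaces of pointed elliptic curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

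\begin{document}

\begin{abstract}
Over the complex numbers, the moduli space $M_{1,n}$ of curves of genus one with $n$ marked points is unirational only for $n\le 10$. We determine the characteristics in which a bound of this kind exists. In characteristic $2$, $3$, $5$ and $7$, the space $M_{1,n}$ is unirational for every $n$. In characteristic $p\ge 11$, it is not even uniruled once $n\ge p$. The parametrizations come from Artin--Schreier covers of the affine line. They also give, in every odd characteristic, non-isotrivial families of curves of genus at least two all of whose fiber powers are unirational.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the unirationality problem for the moduli space $M_{1,n}$ of smooth curves of genus one with $n$ distinct ordered points. The problem asks whether a general elliptic curve, together with $n-1$ general points on it, can be written down in terms of free parameters. In characteristic zero the answer is known.

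\begin{theorem}[{Belorousski \cite{Bel}, Bini--Fontanari \cite{BF}}]
Over $\mathbb{C}$, the variety $M_{1,n}$ is rational for $n\le 10$. Its Kodaira dimension is $0$ for $n=11$ and $1$ for $n\ge 12$.
\end{theorem}

The obstruction at $n=11$ is the canonical form attached to the cusp form $\Delta=\sum\tau(m)t^m$ of weight $12$. In characteristic $p>0$, a differential form obstructs only separable parametrizations. Unirational surfaces with nonzero canonical forms go back to Zariski \cite{Zar} and Shioda \cite{Shi}; see Katsura \cite{Kat} for elliptic surfaces. It is therefore not clear whether the number of marked points must be bounded in characteristic $p$. Our main result settles this question for every $p$.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro-main}
For a prime number $p$, the following are equivalent.
\begin{enumerate}
\item We have $p\in\{2,3,5,7\}$.
\item In characteristic $p$, the variety $M_{1,n}$ is unirational for every $n$.
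\item In characteristic $p$, the variety $M_{1,n}$ is uniruled for infinitely many $n$.
\item For every normalized cuspidal eigenform $f$ of level one, the eigenvalue $a_p(f)$ is divisible by $p$.
\end{enumerate}
\end{theorem}

The main point is the implication from (1) to (2). We do not know of an earlier unirationality result in the literature for any $n\ge 11$. That eigenforms of level one are non-ordinary at small primes is well known, see Hatada \cite{Hat} and Choie--Kohnen--Ono \cite{CKO}. We do not use this fact, and the theorem gives a geometric reason for it.

Let $\cC$ be a family of curves over an open subset of the affine line with coordinate $s$. We call it \emph{additive} if its total space has birational coordinates $x,z$ in which
\[
s=a(x)z^q+b(x)z+c(x),
\]
where $q$ is a power of $p$ and $a/b^q$ is not constant. Choosing a point with prescribed $x$-coordinate on a member of the family then amounts to passing to an Artin--Schreier cover of the $s$-line. A fiber product of any number of these covers is again an affine line (Lemma \ref{lem:line}). Hence all fiber powers of an additive family are unirational. The following families turn out to be additive.

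\begin{theorem}[Theorem \ref{thm:families}]\label{thm:intro-families}
Let $\cC$ be one of the families
\begin{align*}
v^2+uv&=u^3+s && (p=2,3),\\
v^2&=s^2-4u(u^r+1) && (2r+1\ge 5\text{ a power of }p).
\end{align*}
Then, for every $m\ge 1$, the function field of the $m$-th fiber power of $\cC$ has a finite purely inseparable extension which is purely transcendental over $\F_p$.
\end{theorem}

The second family has genus one exactly when $2r+1$ is $5$ or $7$. Together with the first family, this accounts for the four primes of Theorem \ref{thm:intro-main}. For the other primes, the obstruction comes from eigenvalues of Frobenius.

\begin{theorem}[Theorem \ref{thm:negative}]
Assume that $p\ge 11$. Then $M_{1,n}$ is not uniruled for $n\ge p$. If $p\nmid\tau(p)$, then it is not uniruled for $n\ge 11$.
\end{theorem}

This half uses standard tools: the principle that rational curves force Frobenius eigenvalues to be divisible by $p$ (see Esnault \cite{Esn}), and the trace formula for Hecke operators. The two halves combine as follows.

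\begin{corollary}[Corollary \ref{cor:classification}]
Assume that $p\le 7$ or $p\nmid\tau(p)$. Then
\[
M_{1,n}\text{ is }
\begin{cases}
\text{unirational} & \text{if } p\le 7 \text{ or } n\le 10,\\
\text{not uniruled} & \text{if } p\ge 11 \text{ and } n\ge 11.
\end{cases}
\]
\end{corollary}

By Lygeros--Rozier \cite{LR}, the assumption holds for all $p<10^{10}$ except $2411$ and $7758337633$. When it fails, we do not determine the exact value of $n$ at which unirationality stops.

We add some comments on related work. Ulmer \cite{Ulm} constructed non-isotrivial elliptic curves of unbounded rank over $\F_p(t)$, and Pries--Ulmer \cite{PU} obtained large ranks in Artin--Schreier extensions. For $p\le 7$, Theorem \ref{thm:intro-main} shows that one can moreover prescribe a general fiber and arbitrarily many general points on it (Corollary \ref{cor:surfaces}). For $2r+1\ge 9$, the second family of Theorem \ref{thm:intro-families} is non-isotrivial of genus at least two. In characteristic zero, a high fiber power of such a family dominates a positive-dimensional variety of general type, by Caporaso--Harris--Mazur \cite{CHM}, and so is not unirational. The failure of uniform bounds for rational points in characteristic $p$ was shown earlier by Concei\c{c}\~ao--Ulmer--Voloch \cite{CUV}.

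The paper is organized in the following way. Section \ref{sec:additive} treats additive families and parametrizes their fiber powers. Section \ref{sec:families} gives the explicit families and proves unirationality for $p\le 7$. Section \ref{sec:obstruction} derives the obstruction from cusp forms. Section \ref{sec:classification} puts the two sides together.

\subsection*{Notation and convention}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and varieties are geometrically integral. We regard the coarse moduli space $M_{1,n}$ as a variety of dimension $n$ over $\F_p$. A nontrivial automorphism of an elliptic curve fixes at most four points, so $M_{1,n}$ is a fine moduli space for $n\ge 5$.

A variety $X$ of dimension $n$ is \emph{unirational} if there is a dominant rational map $\A^n\dashrightarrow X$ over $k$. It is \emph{uniruled} if there is a dominant rational map $B\times\A^1\dashrightarrow X$ over $k$ with $\dim B=n-1$. These maps may be inseparable. For varieties over finite fields, neither notion depends on $k$. An algebraic integer $\gamma$ is \emph{divisible} by an integer $N$ if $\gamma/N$ is an algebraic integer.

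\section{Fiber powers of additive families}\label{sec:additive}

Here we isolate the property of a family of curves that makes its fiber powers unirational. We fix a power $q=p^e$ with $e\ge 1$.

\subsection{Artin--Schreier covers of the affine line}

\begin{lemma}\label{lem:line}
Let $L$ be a perfect field of characteristic $p$. Let $a_i,b_i\in L^\times$ and $c_i\in L$ for $1\le i\le m$, and assume that the $m$ elements $a_i/b_i^q$ are algebraically independent over $\F_p$. Then the closed subscheme
\[
\Gamma=\{\,a_iz_i^q+b_iz_i+c_i=s \quad (1\le i\le m)\,\}\subset\Spec L[s,z_1,\dots,z_m]
\]
is isomorphic to $\A^1_L$.
\end{lemma}

\begin{proof}
We first work over an algebraic closure $\overline L$. Choose $\lambda_i,\zeta_i\in\overline L$ with
\[
\lambda_i^{q-1}=-b_i/a_i,\qquad a_i\zeta_i^q+b_i\zeta_i+c_i=0.
\]
After the substitution $z_i=\lambda_iw_i+\zeta_i$, the equations of $\Gamma_{\overline L}$ become
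\begin{equation}\label{eq:AS}
w_i^q-w_i=\mu_is,\qquad \mu_i=-\frac{1}{b_i\lambda_i}.
\end{equation}
Thus $\Gamma_{\overline L}$ is an \'etale $\F_q^m$-torsor over the $s$-line. In particular, $\Gamma$ is smooth of dimension one. Since $\mu_i^{q-1}=-a_i/b_i^q$, the elements $\mu_i$ are algebraically independent over $\F_p$, and hence linearly independent over $\F_q$.

Suppose that $\Gamma_{\overline L}$ is disconnected. Then the monodromy group of the torsor is a proper subgroup of $\F_q^m$. It is therefore killed by a homomorphism
\[
\F_q^m\to\F_p,\qquad (\nu_i)_i\mapsto\Tr_{\F_q/\F_p}\Bigl(\sum_i\gamma_i\nu_i\Bigr)
\]
with $(\gamma_i)_i\in\F_q^m\setminus\{0\}$, and the induced $\F_p$-torsor is trivial. This torsor has the coordinate $w=\sum_i\sum_{l=0}^{e-1}(\gamma_iw_i)^{p^l}$, which satisfies
\[
w^p-w=\sum_i\gamma_i(w_i^q-w_i)=\Bigl(\sum_i\gamma_i\mu_i\Bigr)s.
\]
The right hand side has degree exactly one in $s$, so it is not of the form $h^p-h$ with $h\in\overline L[s]$. This contradiction shows that $\Gamma_{\overline L}$ is connected.

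By \eqref{eq:AS}, the curve $\Gamma_{\overline L}$ is now a smooth connected one-dimensional subgroup of $\Ga^{m+1}$. Such a group is isomorphic to $\Ga$ \cite[Theorem 10.9]{Bor}. Since $L$ is perfect, $\Gamma$ has a smooth projective completion over $L$. This completion has genus zero and a single geometric point at infinity. That point is Galois invariant and hence $L$-rational. We conclude that $\Gamma\cong\A^1_L$.
\end{proof}

\subsection{Parametrization}

By a \emph{family of curves} we mean a smooth projective morphism $\cC\to S$ with geometrically connected fibers of dimension one, where $S$ is a nonempty open subset of $\Spec\F_p[s]$. We write $\cC^m=\cC\times_S\dots\times_S\cC$ for its $m$-th fiber power. It is a variety of dimension $m+1$.

\begin{definition}\label{def:additive}
A family of curves $\cC\to S$ is \emph{additive} if its function field has the form $\F_p(\cC)=\F_p(x,z)$ with
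\[
s=a(x)z^q+b(x)z+c(x),
\]
where $q>1$ is a power of $p$ and $a,b,c\in\F_p(x)$ satisfy $ab\ne 0$ and $a/b^q\notin\F_p$.
\end{definition}

\begin{proposition}\label{prop:powers}
Let $\cC\to S$ be an additive family and let $m\ge 1$. Then $\F_p(\cC^m)$ has a finite purely inseparable extension which is purely transcendental over $\F_p$.
\end{proposition}

\begin{proof}
Put $K=\F_p(\cC^m)$, and let $x_i,z_i\in K$ be the pullbacks of $x,z$ by the $i$-th projection. These elements generate $K$ and satisfy
\begin{equation}\label{eq:relations}
a(x_i)z_i^q+b(x_i)z_i+c(x_i)=s.
\end{equation}
Hence $K$ is algebraic over $\F_p(s,x_1,\dots,x_m)$. As $K$ has transcendence degree $m+1$, the elements $s,x_1,\dots,x_m$ are algebraically independent.

Inside an algebraic closure of $K$, put
\[
L_N=\F_p\bigl(x_1^{1/p^N},\dots,x_m^{1/p^N}\bigr),\qquad L=\bigcup_{N\ge 0}L_N.
\]
The field $L$ is perfect. Since $a/b^q$ is not constant, the elements $a(x_i)/b(x_i)^q$ are algebraically independent over $\F_p$. By Lemma \ref{lem:line}, the equations \eqref{eq:relations} define a curve $\Gamma\cong\A^1_L$. The tuple $(s,z_1,\dots,z_m)$ is an $LK$-valued point of $\Gamma$. It lies over the generic point, because $s$ is transcendental over $L$. Therefore
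\[
LK=L(s,z_1,\dots,z_m)=L(t)
\]
for some $t$. For large $N$ we have $t\in L_NK$ and $s,z_1,\dots,z_m\in L_N(t)$. Then
\[
L_NK=\F_p\bigl(x_1^{1/p^N},\dots,x_m^{1/p^N},t\bigr)
\]
is the required extension of $K$.
\end{proof}

\section{Explicit additive families}\label{sec:families}

We now exhibit additive families. Among them is one of genus one with varying moduli for each $p\le 7$.

\subsection{The case $p=2,3$}

Consider the Weierstrass equation
\begin{equation}\label{eq:tate}
v^2+uv=u^3+s.
\end{equation}
It has $c_4=1$ and discriminant $-s-432s^2$. For $p=2,3$ it thus defines a family of elliptic curves over $S=\{s\ne 0\}$, with $j=-1/s$.

\begin{lemma}\label{lem:23}
For $p=2,3$, the family \eqref{eq:tate} is additive.
\end{lemma}

\begin{proof}
Its function field is $\F_p(u,v)$. If $p=2$, we take $(x,z)=(u,v)$ and get $s=z^2+xz-x^3$. If $p=3$, we take $(x,z)=(v,u)$ and get $s=-z^3+xz+x^2$. In both cases $q=p$ and $a/b^q=\pm x^{-p}$.
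\end{proof}

\subsection{The case of odd $p$}

Let $p$ be odd and let $q=2r+1\ge 5$ be a power of $p$. Consider
\begin{equation}\label{eq:hyper}
v^2=h(u),\qquad h(u)=s^2-4u(u^r+1).
\end{equation}
In $\F_p$ we have $r=-1/2$ and $r+1=1/2$, so $h'(u)=-2(u^r+2)$. This polynomial has $r$ distinct nonzero roots $\rho\in\overline{\F}_p$, and each of them satisfies
\begin{equation}\label{eq:critical}
h(\rho)=s^2+4\rho.
\end{equation}
Let $S$ be the open subset of the $s$-line where none of these values vanishes. Over $S$, the polynomial $h$ is separable of degree $r+1$. Hence the usual projective completion of \eqref{eq:hyper} is a family of curves of genus $\lfloor r/2\rfloor$. It has the section $(u,v)=(0,s)$.

\begin{lemma}\label{lem:odd}
The family \eqref{eq:hyper} is additive.
\end{lemma}

\begin{proof}
In the function field $\F_p(s,u,v)$ we have $(s+v)(s-v)=4u(u^r+1)\ne 0$. Put
\[
z=\frac{s+v}{2(u^r+1)},\qquad x=\frac{u}{z^2}.
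\]
Then $u=xz^2$, and
\[
s+v=2z(u^r+1)=2(x^rz^{q}+z),\qquad s-v=\frac{2u}{z}=2xz.
\]
It follows that
\[
s=x^rz^q+(1+x)z,\qquad v=x^rz^q+(1-x)z.
\]
Thus the function field is $\F_p(x,z)$, and $a/b^q=x^r/(1+x)^q$ is not constant.
\end{proof}

Proposition \ref{prop:powers} and the last two lemmas give the following.

\begin{theorem}\label{thm:families}
Let $\cC$ be the family \eqref{eq:tate} with $p=2,3$, or the family \eqref{eq:hyper}. Then, for every $m\ge 1$, the field $\F_p(\cC^m)$ has a finite purely inseparable extension which is purely transcendental over $\F_p$.
\end{theorem}

\begin{remark}
For $q\ge 9$, the family \eqref{eq:hyper} has genus at least two and is not isotrivial. Indeed, by \eqref{eq:critical}, at a point with $s^2=-4\rho$ the polynomial $h$ has one double root and its other roots are simple. The fiber there is an irreducible curve with one node, so it is stable and singular.
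\end{remark}

\begin{remark}
The cases $q=5,7$ of Lemma \ref{lem:odd} were found by looking for elliptic families whose Fourier transform is a Kummer pullback of a Kloosterman sheaf with finite monodromy. For such sheaves, see Gross \cite{Gro}. The proofs here do not depend on this interpretation.
\end{remark}

\subsection{Application to pointed elliptic curves}

The family \eqref{eq:hyper} has genus one for $q=5$ and $q=7$. Let us compute its $j$-invariant.

For $q=5$, the substitution $(u,v)=(-X,2Y)$ gives $Y^2=X^3+X+s^2/4$. Hence
\[
j=\frac{1728\cdot 4}{4+27s^4/16}=\frac{1}{s^4+2}\quad\text{in }\F_5(s).
\]

For $q=7$, we use the classical invariants of a quartic $Au^4+Bu^3+Cu^2+Du+E$:
\[
I=12AE-3BD+C^2,\qquad J=72ACE+9BCD-27AD^2-27EB^2-2C^3.
\]
Outside characteristics $2$ and $3$, the associated curve of genus one has Jacobian $Y^2=X^3-27IX-27J$ \cite{Cre}. For $h=-4u^4-4u+s^2$ we get $I=-48s^2$ and $J=1728$. In characteristic $7$, the Jacobian is thus $Y^2=X^3+s^2X-1$, and
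\[
j=\frac{1728\cdot 4s^6}{4s^6+27}=\frac{s^6}{2-s^6}\quad\text{in }\F_7(s).
\]
Table \ref{tab:families} lists the four families.

\begin{table}[htb]
\centering
\begin{tabular}{cccc}
\toprule
$p$ & equation & $s$ in terms of $x,z$ & $j$\\
\midrule
$2$ & $v^2+uv=u^3+s$ & $z^2+xz-x^3$ & $-1/s$\\
$3$ & $v^2+uv=u^3+s$ & $-z^3+xz+x^2$ & $-1/s$\\
$5$ & $v^2=s^2-4u^3-4u$ & $x^2z^5+(1+x)z$ & $1/(s^4+2)$\\
$7$ & $v^2=s^2-4u^4-4u$ & $x^3z^7+(1+x)z$ & $s^6/(2-s^6)$\\
\bottomrule
\end{tabular}
\medskip
\caption{additive families of elliptic curves}\label{tab:families}
\end{table}

\begin{theorem}\label{thm:positive}
Let $p\in\{2,3,5,7\}$. For every $n\ge 1$, there is a dominant rational map $\A^n\dashrightarrow M_{1,n}$ defined over $\F_p$.
\end{theorem}

\begin{proof}
Since $M_{1,1}$ is the $j$-line, we may assume that $n\ge 2$. Let $\cC\to S$ be the family in Table \ref{tab:families}. It has a section $O$ over $\F_p$: the point at infinity for $p=2,3$, and $(0,s)$ for $p=5,7$. Let $W\subset\cC^{n-1}$ be the open set of tuples $(P_2,\dots,P_n)$ of distinct points different from $O$. We have a morphism
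\[
W\to M_{1,n},\qquad (P_2,\dots,P_n)\mapsto(\cC_s,O,P_2,\dots,P_n).
\]
An elliptic curve over $k$ is determined up to isomorphism by its $j$-invariant. Hence the image of $W(k)$ contains every pointed curve whose $j$-invariant lies in $j(S(k))$. Since $j$ is not constant on $S$, this set of values is cofinite in $k$, and the morphism is dominant. Theorem \ref{thm:families} gives a dominant rational map $\A^n\dashrightarrow W$ over $\F_p$, and we compose the two.
\end{proof}

\section{The obstruction from cusp forms}\label{sec:obstruction}

We turn to the opposite direction. The aim of this section is to show that a cusp form whose $p$-th Hecke eigenvalue is not divisible by $p$ prevents $M_{1,n}$ from being uniruled.

\subsection{Eigenvalues of Frobenius}

Fix a prime $\ell\ne p$, and embeddings of $\overline\Q$ into $\mathbb{C}$ and $\overline\Q_\ell$. For a separated scheme $X$ of finite type over $\F_q$, write $H^i_c(X)=H^i_c(X_{\overline\F_q},\overline\Q_\ell)$. We use two theorems of Deligne on an eigenvalue $\gamma$ of the geometric Frobenius on $H^i_c(X)$.
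\begin{enumerate}
\item[(I)] The number $\gamma$ is an algebraic integer. If $i>\dim X$, it is divisible by $q$ \cite[\S5]{SGA7}.
\item[(W)] We have $|\gamma|\le q^{i/2}$ \cite[3.3.4]{WeilII}.
\end{enumerate}

\begin{definition}
Let $X$ be a variety of dimension $n$ over $\F_q$. An eigenvalue $\gamma$ on $H^n_c(X)$ is \emph{obstructing} if $|\gamma|=q^{n/2}$ and $\gamma$ is not divisible by $q$.
\end{definition}

\begin{lemma}\label{lem:uniruled}
A variety over $\F_q$ with an obstructing eigenvalue is not uniruled.
\end{lemma}

\begin{proof}
Let $X$ be a variety of dimension $n$, let $U\subset X$ be a dense open subset, and put $Z=X\setminus U$. Consider the exact sequence
\[
H^{n-1}_c(Z)\to H^n_c(U)\to H^n_c(X)\to H^n_c(Z).
\]
By (W), the eigenvalues on the first term have absolute value less than $q^{n/2}$. By (I), those on the last term are divisible by $q$. Hence $U$ and $X$ have the same obstructing eigenvalues, and these are birational invariants. Moreover, an obstructing eigenvalue $\gamma$ gives the obstructing eigenvalue $\gamma^d$ over $\F_{q^d}$.

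Suppose that $X$ is uniruled. After enlarging $\F_q$, we have a dominant rational map $B\times\A^1\dashrightarrow X$ over $\F_q$ with $\dim B=n-1$. For a small enough $U$, the normalization $V$ of $U$ in the function field of $B\times\A^1$ is finite and flat over $U$. The composite of pullback and trace on $H^n_c(U)$ is multiplication by the degree. Hence $H^n_c(U)$ injects into $H^n_c(V)$. An obstructing eigenvalue of $X$ is therefore one of $V$, and so one of $B\times\A^1$. However,
\[
H^n_c(B\times\A^1)=H^{n-2}_c(B)(-1),
\]
and all eigenvalues on this space are divisible by $q$ by (I). Thus $X$ has no obstructing eigenvalue.
\end{proof}

\subsection{Counting pointed elliptic curves}

Let $\mathcal{N}_\kappa$ be the set of normalized cuspidal eigenforms of level one and weight $\kappa$. For $f\in\mathcal{N}_\kappa$, let $\alpha_f,\beta_f$ be the roots of $T^2-a_p(f)T+p^{\kappa-1}$. They are algebraic integers. By Deligne's proof of the Ramanujan conjecture \cite[Th\'eor\`eme 8.2]{WeilI}, both have absolute value $p^{(\kappa-1)/2}$.

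For an elliptic curve $E$ over $\F_q$ with Frobenius eigenvalues $\pi,\bar\pi$, put
\[
U_i(E)=\pi^i+\pi^{i-1}\bar\pi+\dots+\bar\pi^i.
\]
This is a universal monic polynomial of degree $i$ in $\pi+\bar\pi$, with coefficients in $\Z[q]$. We need the following form of the Eichler--Selberg trace formula, due to Ihara \cite{Iha} and Deligne \cite{Del}; see also \cite{vdG}. For $q=p^d$,
\begin{equation}\label{eq:trace}
\sum_{E}\frac{U_i(E)}{\#\Aut_{\F_q}(E)}=
\begin{cases}
q & (i=0),\\
0 & (i\text{ odd}),\\
-1-\sum_{f\in\mathcal{N}_{i+2}}(\alpha_f^d+\beta_f^d) & (i>0\text{ even}).
\end{cases}
\end{equation}
Here $E$ runs over the isomorphism classes of elliptic curves over $\F_q$.

\begin{proposition}\label{prop:obstruction}
Let $p$ be any prime. Assume that $a_p(f)$ is not divisible by $p$ for some $f\in\mathcal{N}_\kappa$. Then $M_{1,n}$ is not uniruled for $n\ge\kappa-1$.
\end{proposition}

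\begin{proof}
The weight $\kappa$ is even and at least $12$. We first take $n=\kappa-1$. Since $n\ge 5$, the group $\Aut_{\F_q}(E)$ acts freely on the $(n-1)$-tuples of distinct nonzero points of $E(\F_q)$. Writing $N_E=\#E(\F_q)=q+1-(\pi+\bar\pi)$, we get
\[
\#M_{1,n}(\F_q)=\sum_E\frac{(N_E-1)(N_E-2)\cdots(N_E-n+1)}{\#\Aut_{\F_q}(E)}.
\]
As $n-1$ is even, the numerator is monic of degree $n-1$ in $\pi+\bar\pi$. It therefore equals $U_{n-1}(E)+\sum_{i<n-1}R_i(q)U_i(E)$, for integer polynomials $R_i$ depending only on $n$. By \eqref{eq:trace}, for all $d\ge 1$,
\begin{equation}\label{eq:count}
\#M_{1,n}(\F_{p^d})=-\sum_{g\in\mathcal{N}_\kappa}(\alpha_g^d+\beta_g^d)+\sum_\gamma m_\gamma\gamma^d.
\end{equation}
The last sum is finite, and the integers $m_\gamma$ do not depend on $d$. Each $\gamma$ has the form $p^l$, $p^l\alpha_g$ or $p^l\beta_g$, where $l\ge 0$ and $g$ has weight less than $\kappa$.

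One of $\alpha_f,\beta_f$ is not divisible by $p$; call it $\alpha$. We have $|\alpha|=p^{n/2}$. A number $\gamma$ as above is divisible by $p$ if $l>0$, and has $|\gamma|<p^{n/2}$ if $l=0$. So $\gamma\ne\alpha$, and $\alpha^d$ occurs in \eqref{eq:count} with a negative coefficient. The sequences $(\gamma^d)_{d\ge 1}$ for distinct nonzero $\gamma$ are linearly independent. By the Grothendieck--Lefschetz trace formula, $\alpha$ is therefore an eigenvalue on $H^i_c(M_{1,n})$ for some $i$. We have $i\ge n$ by (W) and $i\le n$ by (I). Thus $\alpha$ is obstructing, and Lemma \ref{lem:uniruled} applies.

For larger $n$ we argue by induction. Suppose that $M_{1,n}$ is not uniruled and that $B\times\A^1\dashrightarrow M_{1,n+1}$ is dominant with $\dim B=n$. This map is not constant on a general line $\{b\}\times\A^1$. The geometric fibers of the forgetful map $M_{1,n+1}\to M_{1,n}$ are open subsets of smooth curves of genus one, so they contain no rational curve. Hence the composite $B\times\A^1\dashrightarrow M_{1,n}$ is dominant and not constant on a general line. Then $M_{1,n}$ is uniruled by \cite[IV.1.3]{Kol}, a contradiction.
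\end{proof}

\subsection{Cusp forms modulo $p$}

It remains to find a suitable eigenform for each $p\ge 11$. The next lemma is well known, and we recall its proof.

\begin{lemma}\label{lem:ordinary}
Let $p\ge 5$ and $f\in\mathcal{N}_{p+1}$. Then $a_p(f)$ is not divisible by $p$.
\end{lemma}

\begin{proof}
We use the theory of Serre and Swinnerton-Dyer \cite[\S3]{SD}. Let $F\in\F_p[[t]]$ be nonzero and the reduction of a modular form of level one and weight $\kappa$. Its filtration $w(F)$ is the least weight of a form with reduction $F$, and $w(F)\equiv\kappa\pmod{p-1}$. Put $\theta=t\,d/dt$. If $p\nmid w(F)$, then $\theta F$ is again such a reduction, and $w(\theta F)=w(F)+p+1$.

Let $\Lambda$ be the lattice of cusp forms of weight $p+1$ with integer coefficients. Let $F=\sum A_mt^m$ be a nonzero element of $\Lambda/p\Lambda\subset\F_p[[t]]$. There is no nonzero modular form of weight two, so $w(F)=p+1$. By induction, we get
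\[
w(\theta^iF)=(i+1)(p+1)\qquad(0\le i\le p-1).
\]
In particular, $F-\theta^{p-1}F=\sum A_{pm}t^{pm}$ is nonzero. Hence $T_pF=\sum A_{pm}t^m$ is nonzero as well. So $T_p$ is injective on $\Lambda/p\Lambda$, and the integer
\[
\det(T_p\mid\Lambda)=\prod_{f\in\mathcal{N}_{p+1}}a_p(f)
\]
is prime to $p$. No factor can then be divisible by $p$.
\end{proof}

\begin{theorem}\label{thm:negative}
Assume that $p\ge 11$. Then $M_{1,n}$ is not uniruled for $n\ge p$. If $p\nmid\tau(p)$, then it is not uniruled for $n\ge 11$.
\end{theorem}

\begin{proof}
The second assertion is Proposition \ref{prop:obstruction} for $f=\Delta$. It implies the first one for $p=13$, because $\tau(13)=-577738\equiv 8\pmod{13}$. If $p\ne 13$, then $p+1$ is either $12$ or an even number at least $16$. Thus $\mathcal{N}_{p+1}$ is not empty, and we apply Lemma \ref{lem:ordinary} and Proposition \ref{prop:obstruction}.
\end{proof}

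\section{The classification}\label{sec:classification}

We can now prove the main result.

\begin{theorem}\label{thm:main}
For a prime number $p$, the following are equivalent.
\begin{enumerate}
\item We have $p\in\{2,3,5,7\}$.
\item In characteristic $p$, the variety $M_{1,n}$ is unirational for every $n$.
\item In characteristic $p$, the variety $M_{1,n}$ is uniruled for infinitely many $n$.
\item For every normalized cuspidal eigenform $f$ of level one, the eigenvalue $a_p(f)$ is divisible by $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{thm:positive} shows that (1) implies (2), and (2) clearly implies (3). Proposition \ref{prop:obstruction} shows that (3) implies (4). Finally, if $p\ge 11$, then the eigenform used in the proof of Theorem \ref{thm:negative} violates (4).
\end{proof}

For $n\le 10$, the classical construction with plane cubics (compare \cite{Bel}) works in every characteristic.

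\begin{lemma}\label{lem:ten}
For $n\le 10$ and every $p$, the variety $M_{1,n}$ is unirational.
\end{lemma}

\begin{proof}
Since the forgetful maps are dominant, it is enough to treat $n=10$. Consider the tuples $(P_1,\dots,P_9)$ of distinct points of $\PP^2$ such that
\begin{itemize}
\item there is a unique cubic $C$ through them, and it is smooth;
\item the third point $P_{10}$ of $C$ on the line $P_1P_2$ differs from $P_1,\dots,P_9$.
\end{itemize}
They form an open subset of $(\PP^2)^9$, which maps to $M_{1,10}$.

Conversely, let $(C,P_1,\dots,P_{10})$ be general, and put $H=P_1+P_2+P_{10}$. Then $3H$ is not linearly equivalent to $P_1+\dots+P_9$. Embed $C$ into $\PP^2$ by $|H|$. A second cubic through $P_1,\dots,P_9$ would cut out the divisor $P_1+\dots+P_9$ on $C$, so there is none. Moreover, $P_1,P_2,P_{10}$ are collinear. Thus the given pointed curve lies in the image.
\end{proof}

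\begin{corollary}\label{cor:classification}
Assume that $p\le 7$ or $p\nmid\tau(p)$. If $p\le 7$ or $n\le 10$, then $M_{1,n}$ is unirational. Otherwise it is not uniruled.
\end{corollary}

\begin{proof}
Combine Theorem \ref{thm:positive}, Theorem \ref{thm:negative} and Lemma \ref{lem:ten}.
\end{proof}

We close with the consequence for elliptic surfaces mentioned in the introduction.

\begin{corollary}\label{cor:surfaces}
Let $p\le 7$ and $n\ge 5$. There is a dense open subset $U\subset M_{1,n}$ with the following property. Any finitely many pointed curves in $U(k)$ occur as fibers of a single non-isotrivial elliptic surface over $\PP^1_k$, with the marked points cut out by $n$ sections.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:positive}, there is a dominant morphism $\varphi\colon V\to M_{1,n}$ with $V$ open in $\A^n$. Take a dense open set $U$ inside its image. After adding points, we may assume that two of the given curves have different $j$-invariants. Lift the given points to $V(k)$. By interpolation, there is a polynomial map $\A^1_k\to\A^n_k$ through all the lifts. Its composite with $\varphi$ is defined on a nonempty open subset of $\A^1_k$. We pull back the universal pointed curve to this subset and take its relatively minimal model over $\PP^1_k$.
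\end{proof}

\end{document}
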